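\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\ga}{\gamma}\newcommand{\kb}{\mathbf k}\newcommand{\w}{\mathsf w}
\newcommand{\fl}{\mathfrak l}\newcommand{\fc}{\mathfrak c}\newcommand{\ft}{\mathfrak t}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\loc}{loc}

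\begin{document}
\title{Universality of $P(\Phi)_2$ for Kac systems with short-range interactions and without detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mourrat and Weber, Shen and Weber, and Iberti derived the dynamical $\Phi^{2n}_2$ equations from Glauber dynamics in which spins interact only through a Kac potential. We prove that these limits are universal. We take an arbitrary exponentially mixing, inversion-symmetric, finite-range particle system on $\Z^2$ and let its rates depend on a Kac average. Near a mean-field critical point of any order, the fluctuation field converges to a Wick-renormalized polynomial SPDE with Green--Kubo coefficients. Reversibility, weak short-range coupling and explicit invariant measures are not needed. For attractive systems, the stationary states converge to the Euclidean $P(\Phi)_2$ measure.
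\end{abstract}

\section{Introduction}

The stochastic quantization equations, solved pathwise in dimension two by Da Prato and Debussche \cite{DPD}, are expected to describe near-critical non-conservative particle systems whose interaction range is large \cite{GLP}. The details of the dynamics should affect only the coefficients. Even detailed balance should be irrelevant, according to the prediction of Grinstein, Jayaprakash and He \cite{GJH}.

For the Glauber dynamics of the Ising--Kac model, convergence was proved in dimension one in \cite{BPRS,FR}, in dimension two in \cite{MW}, in dimension three in \cite{GMW}, and recently on a fractal in \cite{CY}. Hairer and Iberti \cite{HI} treated the planar Gibbs measure. Shen and Weber \cite{SW} obtained $\Phi^6_2$ from the Kac--Blume--Capel model, and Iberti \cite{Ib} constructed single-spin measures leading to vector-valued $\Phi^{2n}_2$ for every $n$.

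These models share a special feature. Given the Kac field, the spins are resampled independently, so the drift of the field is an explicit function of the field. This fails once a nearest-neighbour interaction is added, as in the classical setting of Lebowitz and Penrose \cite{LP}. Without detailed balance, the local equilibria are not even known. For systems with short-range interactions, the closest results we know are the hydrodynamic limit in \cite{GLM}, and the critical fluctuations of the total magnetization of a one-dimensional reaction--diffusion process \cite{DL,CLT}, where the limit is finite-dimensional. The weak universality theorems of \cite{HX,Du} start from stochastic PDEs rather than particles.

In this article the independent spins are replaced by any exponentially mixing finite-range particle system with inversion symmetry. Its rates depend on the Kac average, of range $\ga^{-1}$, of a local observable $g$ with values in $\R^m$. Let $M(u)$ be the stationary mean of $g$ when this average is frozen at the value $u$. Suppose that $M(u)-u$ vanishes to order $N$ at $0$, with leading term $P_N$, and that this degeneracy is linearly stable and generically unfolded by the parameters. Theorem~\ref{thm:main} shows that, for suitably tuned parameters, the fluctuation field converges to the solution of
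\begin{equation}\label{e:spde}
\Lambda\,\partial_tX=\Delta X+{:}P(X){:}+\Sigma^{1/2}\xi .
\end{equation}
Here $\xi$ is space-time white noise, $P-P_N$ is a prescribed polynomial of degree at most $N-2$, and the matrices $\Lambda,\Sigma$ are given by Green--Kubo formulas. The map $P$ need not be odd or a gradient. Theorem~\ref{thm:stat} shows that the stationary states of attractive systems converge to the $P(\Phi)_2$ measure. Thus detailed balance is restored in the limit, as predicted in \cite{GJH}. The examples in Corollary~\ref{cor} include the Ising model with a Kac tail at every subcritical nearest-neighbour coupling, and a model with two-valued spins and pair interactions that converges to $\Phi^6_2$.

The difficulty is the precision required. The field has size $\ga$ and the drift that survives has size $\ga^N$, whereas the error in the usual linear closure has size $\ga^2$. This error contains terms such as $(\nabla X)^2$, which are scale-critical in dimension two. Our main step, Proposition~\ref{prop:BG}, is a Boltzmann--Gibbs principle of arbitrary order. It builds a corrector in finitely many steps. Each step enlarges the length scale by a small power of $\ga^{-1}$ and is written in terms of the field corrected at the previous step. Correctors and higher-order replacement have a long history \cite{KV,GJ}, and the scale-by-scale tuning is inspired by renormalization group treatments of SPDEs \cite{Ku,Du}. The stopping argument is taken from \cite{MW}, and the identification of stationary states through the dynamics from \cite{HI}.

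The results concern the limit $\ga\to0$ in dimension two, with a compact spin space. The tuned parameters come from a finite recursion, and we do not give a closed formula for them.

Section~\ref{s:model} contains the model and the statements. Sections~\ref{s:lin} and~\ref{s:gauss} treat the linearized process. Section~\ref{s:nonlin} constructs the corrector and proves Theorem~\ref{thm:main}, and Section~\ref{s:stat} proves Theorem~\ref{thm:stat}. One kernel estimate is left to the appendix.

\section{Models and main theorem}\label{s:model}

Throughout, $\ga$ is small, constants do not depend on $\ga$, $\ang x=1+|x|$ and $\fl=\log\ga^{-1}$. A quantity is $O(\ga^\infty)$ if it is $O(\ga^k)$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\ga^\infty)$. We write $[F]_{\le p}$ for the Taylor polynomial of degree $p$ of $F(u)$ at $u=0$.

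Let $S$ be a compact metric space, $\mathsf B\subset\Z^2$ a finite square centred at $0$, and $\lambda$ a finite measure on $S^{\mathsf B}$. For $\sigma\in S^{\Z^2}$ and $\eta\in S^{\mathsf B}$, let $\sigma^\eta$ equal $\eta$ on $\mathsf B$ and $\sigma$ elsewhere. Put $\nabla_\eta f(\sigma)=f(\sigma^\eta)-f(\sigma)$, and let $\tau_i$ translate functions by $i\in\Z^2$. The rates $c(\sigma,\eta;u,\theta)\ge0$ depend on $\sigma|_{\mathsf B}$, on a field $u\in\R^m$ and on a finite-dimensional parameter $\theta$. They are smooth in $(u,\theta)$, with jointly continuous derivatives of every order. Set
\[
L_{u,\theta}f=\int c(\cdot,\eta;u,\theta)\,\nabla_\eta f\,\lambda(d\eta),\qquad
\cG_{u,\theta}=\sum_{i\in\Z^2}\tau_iL_{u,\theta}\tau_{-i}.
\]
We call the process generated by $\cG_{u,\theta}$ the \emph{medium}. For finite $S$ it is a general translation-invariant finite-range particle system.

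We measure lengths in units of the Kac range, so that site $i$ sits at $x=\ga i$ and $\tau_x$ means $\tau_i$. For functions on $\ga\Z^2$, $\int dx$ means $\ga^2\sum_x$. Fix an even $K\in C_c^\infty(\R^2)$ with $K\ge0$, $\int_{\R^2}K=1$ and $\int_{\R^2}x\otimes x\,K=2I$. Let $K_\ga$ be its restriction to $\ga\Z^2$, normalized to have integral one. Fix a continuous $\R^m$-valued function $g$ of $\sigma|_{\mathsf B}$. The \emph{Kac dynamics} $(\sigma_t)$ on the torus $(\Z/n\Z)^2$ has generator
\begin{equation}\label{e:gen}
\mathscr Lf(\sigma)=\sum_i\big(\tau_iL_{u_i,\theta}\tau_{-i}f\big)(\sigma),\qquad
u_i=\int K_\ga(y-\ga i)\,\tau_yg(\sigma)\,dy .
\end{equation}
Configurations on the torus are identified with periodic configurations on $\Z^2$.

\subsection{Assumptions on the medium}

Let $\osc_if$ be the largest change in $f$ caused by changing the spin at $i$.
\begin{itemize}
\item[(M0)] \emph{Symmetry.} The data $c,\lambda,g$ are invariant under $i\mapsto-i$. In addition, a group, possibly trivial, acts on $S$ by homeomorphisms and orthogonally on $\R^m$. Its elements $s$ preserve $\lambda$ and satisfy $g(s\sigma)=sg(\sigma)$ and $c(s\sigma,s\eta;su,\theta)=c(\sigma,\eta;u,\theta)$. The word \emph{equivariant} refers to this group.
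\item[(M1)] \emph{Mixing.} For $(u,\theta)$ near $0$ there are probability measures $\mu_{u,\theta}$ such that, with uniform constants $C,c>0$ and for all continuous $f$,
\[\|e^{t\cG_{u,\theta}}f-\mu_{u,\theta}(f)\|_\infty\le Ce^{-ct}\textstyle\sum_i\osc_if .\]
\end{itemize}
The function $M_\theta(u)=\mu_{u,\theta}(g)$ is then smooth (Lemma~\ref{lem:medium}). Fix $N\ge2$.
\begin{itemize}
\item[(M2)] \emph{Criticality.} $M_0(u)=u+P_N(u)+O(|u|^{N+1})$, with $P_N$ homogeneous of degree $N$.
\item[(M3)] \emph{Unfolding.} For some linear subspace $\Theta$ of parameters, $\vartheta\mapsto[\partial_\theta M_0\,\vartheta]_{\le N-2}$ is a bijection from $\Theta$ onto the equivariant polynomial maps $\R^m\to\R^m$ of degree at most $N-2$.
\end{itemize}
For $m=1$ and $N=3$, (M3) asks for two parameters, or for one in the presence of spin-flip symmetry. We drop the subscripts when $(u,\theta)=0$. Define
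\[
\psi=\int_0^\infty e^{t\cG}g\,dt,\qquad \rho_t(i)=\mu\big(\partial_uL\,\tau_ie^{t\cG}g\big)\in\R^{m\times m},\qquad \rho_t=\sum_i\rho_t(i).
\]
The response function $\rho_t$ has integral $\partial_uM_0(0)=I$, by Lemma~\ref{lem:medium}(c). The coefficients in \eqref{e:spde} are
\begin{equation}\label{e:GK}
\Lambda=\int_0^\infty t\rho_t\,dt,\qquad \Sigma=\sum_i\mu\big(g\otimes\tau_i\psi+\psi\otimes\tau_ig\big).
\end{equation}
Thus $\Sigma$ is the space-time integral of the stationary covariance of $g$.
\begin{itemize}
\item[(M4)] \emph{Linear stability.} The eigenvalues of $\Lambda$ have positive real part. With $\hat K$ the Fourier transform of $K$, the matrix $I-\hat K(\omega)\int_0^\infty e^{-\zeta t}\rho_t\,dt$ is invertible for $\operatorname{Re}\zeta\ge0$, $\omega\in\R^2$, $(\zeta,\omega)\ne0$.
\end{itemize}

For finite totally ordered $S$ and $m=1$, we call the model \emph{attractive} if $g$ is increasing and the following holds. Whenever $\sigma\le\sigma'$ and $u\le u'$, the jumps of $L_{u,\theta}$ from $\sigma$ and of $L_{u',\theta}$ from $\sigma'$ can be coupled so as to preserve the order.

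\begin{remark}\label{rem:M4}
Since $|\hat K(\omega)|<1$ for $\omega\ne0$, (M4) holds whenever $\rho_t$ is symmetric and nonnegative. This is so for attractive models. It is also so for reversible media in which $u$ is conjugate to $g$, meaning $\partial_u\mu(f)=\beta\sum_i\mu(f\tau_ig)$ with $\beta>0$. Indeed, in that case $\rho_t=-\beta\sum_i\mu(\cG e^{t\cG}g\otimes\tau_ig)$.
\end{remark}

\subsection{Rescaling and the initial condition}

Let $\cA$ be the algebra of continuous functions on $S^{\Z^2}$ for which all the norms $|f|_k=\|f\|_\infty+\sum_i\ang i^k\osc_if$ are finite, and let $\cA_0=\{f\in\cA:\mu(f)=0\}$. Let $\cB$ be the space of maps $f:\ga\Z^2\to\cA_0$ for which all the norms
\[
\|f\|_{k,L}=\int\ang{x/L}^k\sup_{|y-x|\le1}|f(y)|_k\,dx,\qquad 1\le L\le\infty,
\]
are finite. An element of $\cB$ represents the average $f[\sigma]=\int(\tau_xf(x))(\sigma)\,dx$. We write $f[\pi]$ for its expectation under a law $\pi$. We also put $\tau_zf=f(\cdot-z)$ and $w*f=\int w(z)\tau_zf\,dz$. The field $f[t,x]=(\tau_xf)[\sigma_t]$ is extended to be constant on lattice squares. Two elements of $\cB^m$ are central:
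\[h=K_\ga g,\qquad\Psi=K_\ga\psi .\]
The first is the Kac field in \eqref{e:gen}, and the second is the slow variable of the system. As in \cite{MW,Ib}, we set
\[
n=\lfloor\ga^{-(N+1)/2}\rfloor,\qquad\ell=\ga n,\qquad X_\ga(t,x)=\ga^{-1}h[\ell^2t,\ell x],\quad x\in\T^2=(\R/\Z)^2 .
\]

A random configuration $\sigma$ has \emph{size $a$} if for every $p$ there is $k$ such that $\|f[\sigma]\|_{L^p}\lesssim a\|f\|_{k,\infty}$ for all $f\in\cB$. Let $\cC^\nu$ denote the closure of the smooth functions in $B^\nu_{\infty,\infty}(\T^2)$. We assume:
\begin{itemize}
\item[(I1)] $\sigma_0$ has size $\ga^{1-\kappa}$ for every $\kappa>0$.
\item[(I2)] $X^0_\ga=\ga^{-1}\Lambda^{-1}\Psi[0,\ell\,\cdot]$ converges in law to some $X^0$, in $\cC^{-\nu}$ for every $\nu>0$.
\end{itemize}
Condition (I1) says that all local averages, and not only that of $g$, start close to equilibrium. Examples are given in Remark~\ref{rem:init} and Section~\ref{s:stat}.

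\subsection{Limiting SPDE}\label{s:spde}

Let $H_t$ be the kernel of $e^{t\Lambda^{-1}\Delta}\Lambda^{-1}$. Let $Z$ solve $\Lambda\partial_tZ=\Delta Z+\Sigma^{1/2}\xi$ on $\T^2$ with $Z(0)=0$, where $\xi$ is independent of $X^0$. For a symmetric matrix $\fc$, the Hermite polynomials are $\mathcal H_\kb(z,\fc)=e^{-\frac12\fc:\nabla^2}z^\kb$. Define $Z^{:\kb:}$ as the limit of $\mathcal H_\kb(Z_\varsigma,\operatorname{Cov}Z_\varsigma(1,0))$ as the scale $\varsigma$ of a spatial mollification tends to $0$. Following \cite{DPD}, the solution of \eqref{e:spde} is $X=Z+Y$, where
\begin{equation}\label{e:Y}
\Lambda\partial_tY=\Delta Y+\sum_{|\kb|\le N}\frac{\partial^\kb P(Y)}{\kb!}Z^{:\kb:}+\mathcal F,\qquad Y(0)=X^0,
\end{equation}
with $\mathcal F=0$. The forcing $\mathcal F$ is included for later use.

We recall the deterministic theory. Let $\nu\le1/(10N)$, $X^0\in\cC^{-\nu}$, and $Z^{:\kb:},\mathcal F\in L^4_{\rm loc}([0,\infty);\cC^{-\nu})$. Write $Y=e^{t\Lambda^{-1}\Delta}X^0+v$. The first term has $\cC^{2\nu}$ norm $O(t^{-3\nu/2})$, and the product $\cC^{2\nu}\times\cC^{-\nu}\to\cC^{-\nu}$ is continuous. The Duhamel formula for $v$ in $\cC^{1/2}$ therefore involves the weight $(t-s)^{-1/4-\nu/2}s^{-3N\nu/2}$, whose norm in $L^{4/3}(0,t)$ is a positive power of $t$. Picard iteration gives a unique maximal solution $v\in C([0,T_*);\cC^{1/2})$. If $T<T_*$, then $v$ exists on $[0,T]$ for all nearby data and depends continuously on them.

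When $m=1$, $N$ is odd, $P$ has negative leading coefficient and $\Sigma>0$, we have $T_*=\infty$ and $X$ is a Markov process \cite{MWg,TW}. By \cite{RZZ}, its unique invariant law is the $P(\Phi)_2$ measure, with formal density
\begin{equation}\label{e:measure}
\exp\Big(-\frac2\Sigma\int_{\T^2}\big(\tfrac12|\nabla\phi|^2-{:}\mathsf P(\phi){:}\big)\Big),\qquad \mathsf P'=P .
\end{equation}

\begin{theorem}\label{thm:main}
Assume (M0)--(M4). Let $P-P_N$ be an equivariant polynomial map of degree at most $N-2$, let $\theta^\circ_\ga=O(\ga^2)$, and let $\kappa_0\in(0,\frac12)$. There are parameters $\theta_\ga\in\theta_\ga^\circ+\Theta$ with $|\theta_\ga|\le\ga^{2-\kappa_0}$ such that the following holds for all initial laws satisfying (I1) and (I2).

For $T>0$, small $\nu>0$ and any sequence $\ga\to0$, the processes can be coupled so that, for every $t_0\in(0,T)$,
\[
\mathbf 1_{\{T<T_*\}}\sup_{t_0\le t\le T}\|X_\ga(t)-X(t)\|_{\cC^{-\nu}}\longrightarrow0\quad\text{in probability}.
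\]
In particular, if $T_*=\infty$ almost surely, then $X_\ga\to X$ in law in $\mathcal D([t_0,T];\cC^{-\nu})$.
\end{theorem}

Time $0$ is excluded because (I2) concerns $\Psi$, and $h$ needs a short time to adjust to it. For the single-site rates of \cite{MW,Ib} one has $\psi=g$, $\Lambda=I$ and $\Sigma=2I$.

\begin{theorem}\label{thm:stat}
Assume in addition that the model is attractive for $\theta$ near $0$, and that $P_N\ne0$ and $\Sigma>0$. Assume that (M1) holds uniformly for $u\in[\min g,\max g]$ and small $\theta$, and that $u(M_0(u)-u)<0$ for all $u\neq0$ in this interval. Let $\pi_\ga$ be any stationary law of the Kac dynamics with parameter $\theta_\ga$. Then the law of $X_\ga(0)$ under $\pi_\ga$ converges in $\cC^{-\nu}$ to the measure \eqref{e:measure}.
\end{theorem}

For examples, take $S=\{\pm1\}$, let $g$ be the spin $\sigma_0$ at the origin, and flip this spin at rate
\[
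\tfrac12\Big(1-\sigma_0\tanh\big(J_1(\sigma_{e_1}+\sigma_{-e_1})+J_2(\sigma_{e_2}+\sigma_{-e_2})+\beta(u-\varrho\sigma_0)+b\big)\Big)+\varepsilon\tilde c(\sigma).
\]
Here $\theta$ is the deviation of $(J_1,J_2,\beta,b,\varrho)$ from a critical value with $\varrho=0$. The offset $\theta_\ga^\circ$ lets us take $\varrho=\ga^2K_\ga(0)$, which removes the self-interaction. For $\varepsilon=0$ we then have exactly the heat-bath dynamics of an Ising model with nearest-neighbour and Kac couplings.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] Let $\varepsilon=b=0$ and $J_1=J_2=J\in[0,J_c)$, where $J_c$ is Onsager's critical coupling. Let $m_J$ be the magnetization of the nearest-neighbour model as a function of the external field. Both theorems apply at $\beta=1/m_J'(0)$, with $P_3(u)=\frac16\beta^3m_J'''(0)u^3$.
\item[(ii)] Let $\varepsilon=b=J_2=0$. Theorem~\ref{thm:main} applies at the tricritical point $J_1=-\frac14\log3$, $\beta=\sqrt3$ of Nagle \cite{Na}, with $P_5(u)=-\frac3{10}u^5$.
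\item[(iii)] Let $J_1=J_2=0$, and let $\tilde c$ be any attractive, inversion-symmetric, finite-range flip rate, such as a majority rule. For every small fixed $\varepsilon>0$, both theorems apply with $N=3$ at a suitable point $(\beta,b)$, after shifting $g$ and $u$ by a constant.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case (M4) follows from Remark~\ref{rem:M4}. In (i) and (iii), $\Sigma>0$ because stationary attractive spin-flip systems that are ergodic have nonnegative space-time correlations \cite{Li}. In (i) and (ii) we use spin-flip symmetry.

(i) For $J<J_c$ and any external field, the medium converges exponentially fast in the uniform norm \cite{MO}. For attractive spin-flip systems this property has a finite-time criterion: the probability $q(t)$ that the extremal processes disagree at the origin obeys $q(2t)\lesssim\ang t^2q(t)^2+e^{-2t}$, see \cite{AH}. Hence it is stable under perturbation of the rates, with locally uniform constants, and (M1) holds. We have $M(u)=m_J(\beta u)$. The Lebowitz inequality gives $m_J'''(0)\le-2$, and the GHS inequality makes $m_J$ concave on $[0,\infty)$. The remaining hypotheses follow, with $\Theta$ the $\beta$-axis.

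(ii) Dobrushin's condition $2\tanh|J_1|<1$ gives (M1) \cite[Ch.~I]{Li}. With $s=e^{2J_1}$ and $y=\beta u$,
\[
M(u)=\frac{s\sinh y}{\sqrt{1+s^2\sinh^2y}}=s\Big(y+\big(\tfrac16-\tfrac{s^2}2\big)y^3+\big(\tfrac1{120}-\tfrac{s^2}4+\tfrac{3s^4}8\big)y^5\Big)+O(y^7).
\]
This gives (M2), and (M3) with the parameters $(\beta,J_1)$.

(iii) Dobrushin's condition holds, and $M$ is close to $\tanh(\beta u+b)$ in $C^4$. The implicit function theorem solves $M(u)=u$, $M'(u)=1$, $M''(u)=0$ near $(u,\beta,b)=(0,1,0)$. Condition (M3) and the sign condition persist from $\varepsilon=0$.
\end{proof}

\section{The linearized process}\label{s:lin}

In the estimates below, $k$ is arbitrary and $k'$ is a sufficiently large index depending on $k$. We write $f=O_L(\delta)$ if $\|f\|_{k,L}\lesssim\delta$ for every $k$. In linear statements that assume $f=O_L(1)$, each norm in the conclusion is bounded by a multiple of a single norm of $f$.

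\subsection{The linearized generator}

\begin{lemma}\label{lem:medium}
For $f\in\cA$, uniformly in $\eta$ and in $(u,\theta)$ near $0$:
\begin{enumerate}
\item[(a)] $|\nabla_\eta\tau_if|_k\lesssim\ang i^{-k}|f|_{k'}$. In particular $\cG_{u,\theta}$ and its derivatives are continuous on $\cA$.
\item[(b)] $|e^{t\cG_{u,\theta}}f-\mu_{u,\theta}(f)|_k\lesssim e^{-ct}|f|_{k'}$, with $c>0$ independent of $k$.
\item[(c)] $\mu_{u,\theta}(f)$ is smooth in $(u,\theta)$, and each derivative is bounded by a norm of $f$. Moreover $\partial_u\mu(f)=\int_0^\infty\mu(\partial_u\cG\,e^{t\cG}f)\,dt$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\|\nabla_\eta\tau_if\|_\infty\lesssim\ang i^{-k'}|f|_{k'}$, and $\osc_j\nabla_\eta\tau_if\le2\ang{j-i}^{-k'}|f|_{k'}$ for $j\notin\mathsf B$. Use the better of these two bounds.

(b) Freezing the spins outside the ball of radius $|j|/2$ changes $f$ by $O(\ang j^{-k'}|f|_{k'})$. Finite speed of propagation \cite[Ch.~I]{Li} then gives $\osc_je^{t\cG_{u,\theta}}f\lesssim\ang j^{-k'}|f|_{k'}$ for $|j|\ge Ct$. For these $j$, take the geometric mean with (M1). For the other $j$, use (M1) alone.

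(c) For two parameter values, with generators $\cG_1,\cG_2$ and invariant laws $\mu_1,\mu_2$, we have $\mu_2(f)-\mu_1(f)=\int_0^\infty\mu_2((\cG_2-\cG_1)e^{t\cG_1}f)\,dt$. By (a) and (b), iterating this identity gives Taylor expansions of every order with locally uniform remainders.
\end{proof}

In particular $\cG^{-1}=-\int_0^\infty e^{t\cG}dt$ is continuous on $\cA_0$. Operators on $\cA_0$ act pointwise on $\cB$. A jump $\eta$ at the site $z$ changes $f[\sigma]$ by
\begin{equation}\label{e:jump}
\ga^2\,\tau_z\big(d_\eta f(z)\big)(\sigma),\qquad d_\eta f(z)=\sum_i\nabla_\eta\tau_i\big(f(z+\ga i)\big)\in\cA .
\end{equation}
By Lemma~\ref{lem:medium}(a), $|d_\eta f(z)|_k\lesssim f^*(z):=\sup_y\ang{y-z}^{-k_1}|f(y)|_{k_2}$, where $k_1$ is as large as we please and $k_2$ depends on $k,k_1$. The function $f^*$ varies by a bounded factor on unit balls. Both $\sup f^*$ and $\int\ang{z/L}^kf^*(z)\,dz$ are $O(\|f\|_{k',L})$.

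Linearizing \eqref{e:gen} around $\mu$ gives the following operator on $\cB$, in which $\w f$ is a row vector:
\[
Af=\cG f+\w f*h,\qquad \w f(z)=\mu\Big(\int\partial_uc(\cdot,\eta;0,0)\,d_\eta f(z)\,\lambda(d\eta)\Big).
\]
Since $\cG\Psi=-h$, every $f\in\cB$ splits into a slow part and a remainder:
\begin{equation}\label{e:split}
f=\w f*\Psi+\cG^{-1}Af .
\end{equation}

Let $f_t$ solve $\partial_tf_t=Af_t$ with $f_0=f$, and put $w_t=\w f_t$ and $w^0_t=\w(e^{t\cG}f)$. Applying $\w$ to Duhamel's formula gives a Volterra equation for $w$. Its solution yields
\begin{equation}\label{e:volt}
f_t=e^{t\cG}f+\int_0^tw_{t-s}*e^{s\cG}h\,ds,\qquad w_t=w_t^0+\int_0^tw^0_s*G_{t-s}\,ds .
\end{equation}
Here the kernel $G_t(x)$ has Fourier--Laplace transform
\begin{equation}\label{e:Ghat}
\big(I-\hat K_\ga(\omega)\hat\rho(\zeta,\omega)\big)^{-1}-I,\qquad
\hat\rho(\zeta,\omega)=\int_0^\infty e^{-\zeta t}\sum_j\cos(\ga\omega\cdot j)\rho_t(j)\,dt ,
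\end{equation}
where we used that $\rho_t(j)$ is even in $j$. Let $p^k_t(x)=\ang t^{-1}\ang{x/\ang t^{1/2}}^{-k}$, and let $\nabla$ denote difference quotients on $\ga\Z^2$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:G}
For $2a+|b|\le2$ and $t>0$ we have $|\partial_t^a\nabla^bG_t|\lesssim\ang t^{-a-|b|/2}p_t^k$. For $t\ge1$ we have $|G_t-H_t|\lesssim(t^{-1}+\ga)^{1/2}p_t^k$.
\end{lemma}

Define the row vectors $\alpha(f)=\int_0^\infty\!\int w_s^0(y)\,dy\,ds$ and $\beta_l(f)=\int_0^\infty\!\int y_lw_s^0(y)\,dy\,ds$, for $l=1,2$. Under inversion of $f$, $\alpha$ is unchanged and $\beta_l$ changes sign. By Lemma~\ref{lem:medium}(c) and \eqref{e:GK},
\begin{equation}\label{e:alpha}
\alpha(f)=\partial_uf[\mu_{u,0}]\big|_{u=0},\qquad\alpha(h)=I,\qquad\alpha(\Psi)=\Lambda .
\end{equation}

\begin{proposition}\label{prop:sg}
Let $f=O_L(1)$.
\begin{enumerate}
\item[(a)] $f_t$ and $\ang tAf_t$ are $O_{L+\sqrt t}(1)$, and $\sup_x|f_t(x)|_k\lesssim\ang t^{-1}$.
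\item[(b)] For $t\ge L^2$, $\ f_t=\big(\alpha(f)G_t-\sum_l\beta_l(f)\nabla_lG_t\big)*\Psi+O_{\sqrt t}(L^2/t)$.
\item[(c)] If $L=1$, then $|f_t(x)|_k+\ang t|Af_t(x)|_k\lesssim p^k_t(x)$, and for $t\ge1$
\[|w_t(x)-\alpha(f)H_t(x)|+|f_t(x)-\alpha(f)H_t(x)\psi|_k\lesssim(t^{-1}+\ga)^{1/2}p_t^k(x).\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:medium}, $w^0_s$ and $\partial_sw^0_s$ are $O_L(e^{-cs})$, with the obvious meaning for vector-valued functions. Insert Lemma~\ref{lem:G} into \eqref{e:volt}. To estimate $Af_t=\partial_tf_t$, let the derivative fall on $G_{t-s}$ and $w_{t-s}$; the boundary terms decay exponentially. This proves (a) and the first claim in (c). Setting $G_t=0$ for $t<0$, Taylor's formula gives, for $t\ge1$ and $s\ge0$,
\[
|G_{t-s}(x-y)-G_t(x)+y\cdot\nabla G_t(x)|\lesssim\ang s^{k'}\ang y^2\ang{y/\sqrt t}^{k}\,t^{-1}p_t^k(x).
\]
Integrating against $w_s^0(y)$ gives the expansion of $w_t$. By \eqref{e:split} and the bounds on $Af_t$, this proves (b). Together with the comparison of $G_t$ and $H_t$, it also proves the rest of (c).
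\end{proof}

\subsection{Stopping time and an a priori bound}\label{s:stop}

Formula \eqref{e:jump} carries over to the torus. Freeze, in each $f(x)$, the spins at distance more than $n/8$, and recentre. This changes $f$ by $O(\ga^\infty)$, and the resulting functions feel at most one periodic copy of each jump. Hence \eqref{e:jump} holds on the torus, up to $O(\ga^\infty)$, with $d_\eta f(z)$ summed over the periodic copies of $z$. Our time intervals are polynomial in $\ga^{-1}$, so we omit these errors.

For a time-dependent observable $F_s$, let
\[
\mathsf M_t(F)=F_t(\sigma_t)-F_0(\sigma_0)-\int_0^t(\partial_s+\mathscr L)F_s(\sigma_s)\,ds
\]
be its Dynkin martingale. Suppose that the change in $F_s(\sigma_s)$ under any jump at $z$ has $L^p$ norm at most $b_s(z)$, where $p\ge2$. The rates are bounded, so the Burkholder--Rosenthal and Minkowski inequalities give
\begin{equation}\label{e:BR}
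\|\mathsf M_t(F)\|_{L^p}\lesssim\Big(\int_0^t\sum_zb_s(z)^2ds\Big)^{1/2}+\sup b .
\end{equation}

\begin{lemma}\label{lem:apriori}
Replace the $u_i$ in \eqref{e:gen} by any predictable processes with $|u_i|\le a$, and let $|\theta|\le a\le1$. Then, for all $t\ge0$,
\[\|f[\sigma_t]-(e^{t\cG}f)[\sigma_0]\|_{L^p}\lesssim(a+\ga)\|f\|_{k',\infty}.\]
The same holds, with the corresponding centring, around any other point $(u,\theta)$ at which the bound in (M1) is valid.
\end{lemma}

\begin{proof}
Take $F_s=e^{(t-s)\cG}f$ with $\|f\|_{k',\infty}=1$. The rates differ from those of $\cG$ by $O(a)$. So $|(\partial_s+\mathscr L)F_s|\lesssim ae^{-c(t-s)}$, by \eqref{e:jump} and Lemma~\ref{lem:medium}(b). In \eqref{e:BR} we can take $\sup b\lesssim\ga^2$ and $\sum_zb_s(z)^2\lesssim\ga^2e^{-c(t-s)}$.
\end{proof}

\begin{remark}\label{rem:init}
Let $X^0$ be smooth, and let $\sigma_0$ be stationary for the dynamics with $\theta=0$ and frozen fields $u_i=\ga X^0(i/n)$. Letting $t\to\infty$ in the lemma gives (I1). Expanding the drift in its proof to first order gives $X^0_\ga=X^0+o(1)$ plus a martingale term. By \eqref{e:BR}, this term is $O(1)$ pointwise and $O(\ell^{-1})$ against smooth test functions, in every $L^p$. So (I2) holds too.
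\end{remark}

Put $a_0=\ga^{1/(2N)}$. From now on $|\theta|\le\ga$. For a level $a\in[\ga,a_0]$, let
\[\ft=\inf\{t:\sup_x|h[t,x]|>a\}.\]
The \emph{stopped dynamics} follows \eqref{e:gen} up to time $\ft$ and uses $u_i=0$ afterwards. By Lemma~\ref{lem:apriori}, if $\sigma_0$ has size $a$, then so does $\sigma_t$ for the stopped dynamics, uniformly in $t$. We work with this dynamics unless stated otherwise.

\section{Tightness and convergence for the linearized system}\label{s:gauss}

Let $f$ be either $h$ or $\Lambda^{-1}\Psi$, so that $\alpha(f)=I$. Define the stochastic convolution and its rescaling by
\[
\mathsf Z^f(t,x)=\mathsf M_t(s\mapsto\tau_xf_{t-s}),\qquad Z_\ga(t,x)=\ga^{-1}\mathsf Z^f(\ell^2t,\ell x).
\]
For $y\in\T^2$ put $\phi_s^\eta(y)=\ell^2\sum_{z\equiv\ell y}d_\eta f_{\ell^2s}(z)\in\cA^m$, the sum being over periodic copies. By \eqref{e:jump}, the martingales defining $Z_\ga(t,x)$ and $Z_\ga(t',x')$ have jumps $O(\ga)$. In macroscopic time $s$, their predictable bracket has density
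\begin{equation}\label{e:bracket}
\int_{\T^2}dy\ \tau_{\ell y}\int c\ \phi^\eta_{t-s}(y-x)\otimes\phi^\eta_{t'-s}(y-x')\,\lambda(d\eta),
\end{equation}
evaluated at the current configuration and field. Let $C_\ga(t,x;t',x')$ be obtained by setting $(u,\theta)=0$ in \eqref{e:bracket}, taking the mean under $\mu$, and integrating over $s\in[0,t\wedge t']$. Define
\[
\fc_\ga(t)=C_\ga(t,0;t,0),\qquad\fc_\ga=\fc_\ga(1),\qquad Z_\ga^{:\kb:}=\mathcal H_\kb(Z_\ga,\fc_\ga).
\]
The matrix $\fc_\ga$ does not depend on $\theta$, and it is invariant under the group in (M0).

\begin{proposition}\label{prop:Z}
We have $\fc_\ga=O(\fl)$. Let $\sigma_0$ have size $a$, and let $T,\nu,\kappa>0$ and $p<\infty$. Then $\sup_{t\le T}\|Z_\ga(t)\|_\infty\le\ga^{-\kappa}$ w.o.p. Moreover, $Z_\ga\to Z$ in $\mathcal D([0,T];\cC^{-\nu})$ and $Z_\ga^{:\kb:}\to Z^{:\kb:}$ in $L^p([0,T];\cC^{-\nu})$ for $|\kb|\le N$, jointly in law. The limit is asymptotically independent of $\sigma_0$.
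\end{proposition}

\begin{proof}
\emph{Covariance.} Put $\bar s=s+\ell^{-2}$. By Proposition~\ref{prop:sg}(c), for $s\le T$,
\begin{equation}\label{e:phi}
|\phi^\eta_s(y)|_k+\bar s\,|\partial_s\phi_s^\eta(y)|_k\lesssim\bar s^{-1}\ang{y/\sqrt{\bar s}}^{-k}.
\end{equation}
Also, for each $s>0$, $\phi_s^\eta(y)$ converges to the periodization of $H_s(y)$ applied to $\mathsf d_\eta=\sum_i\nabla_\eta\tau_i\psi$. Since $\mu(\cG(\psi\otimes\tau_i\psi))=0$ and $\cG\psi=-g$, we have $\mu\int c\,\mathsf d_\eta\otimes\mathsf d_\eta\,\lambda(d\eta)=\Sigma$. Hence $C_\ga$ converges off the diagonal to the covariance of $Z$, and
\begin{equation}\label{e:log}
|C_\ga(t,x;t',x')|\lesssim\min\big(\fl,\ \log(2+|x-x'|^{-1})\big).
\end{equation}
Similarly, $\fc_\ga(t)-\fc_\ga$ is $O(1+|\log t|)$ and converges to its continuum counterpart.

\emph{Tightness.} By \eqref{e:BR} and \eqref{e:phi}, $\|Z_\ga(t,x)\|_{L^p}\lesssim\fl^{1/2}$. Let $\Pi_j$ be the Littlewood--Paley blocks, whose kernels are $O(1)$ in $L^1$ and $O(2^j)$ in $L^2$. Young's inequality gives, for $0<b\le\frac14$,
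\[
\|\Pi_j(Z_\ga(t)-Z_\ga(t'))(x)\|_{L^p}\lesssim\Big(\int_0^T\!\min\big(4^j,\tfrac1s,\tfrac{|t-t'|^2}{s^3}\big)ds\Big)^{1/2}+\ga\lesssim(4^j|t-t'|)^b+\ga .
\]
For $b<\nu/2$ and large $p$ this yields $\E\|Z_\ga(t)-Z_\ga(t')\|^p_{\cC^{-\nu}}\lesssim|t-t'|^{bp}+\ga^p$. Kolmogorov's criterion therefore applies on the time grid of microscopic mesh $n^{-2}$. Between grid points there are w.o.p.\ at most $\ga^{-1/2}$ jumps, each changing $f[t,x]$ by $O(\ga^2)$. Also $\mathsf Z^f(t,x)-f[t,x]$ is Lipschitz in $t$ with constant $O(\fl)$. So $Z_\ga$ oscillates by $O(\ga^{1/2})$ between grid points. This gives tightness with continuous limits. A union bound over the grid gives the uniform estimate.

\emph{Moments.} Let $Z^G_\ga$ be the centred Gaussian field with covariance $C_\ga$. Let $F$ be a fixed polynomial in the values of a field at finitely many points, and let $\Xi$ be a function of $\sigma_0$ with $|\Xi|\le1$. We claim that, uniformly in the points,
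\begin{equation}\label{e:lind}
\E[\Xi\,F(Z_\ga)]=\E[\Xi]\,\E[F(Z_\ga^G)]+O(a\,\fl^C).
\end{equation}
Let $M_s$ be the vector of martingales with these terminal values. Let $C(s)$ be the deterministic version of its bracket, defined as for $C_\ga$. The rates are within $O(a)$ of their values at $(u,\theta)=0$, the configuration has size $a$, and the bound \eqref{e:phi} varies by a bounded factor on the scale $\ell^{-1}$. Hence $\ang M-C$ has total variation $O(a\fl)$ in every $L^p$. Apply It\^o's formula to $(e^{\frac12(C(T)-C(s)):\nabla^2}F)(M_s)$. The time derivative cancels the second-order term, up to an integral against $d(\ang M-C)$. The higher-order terms carry an extra factor $\ga$ from the jump size. All moments of $M$ are bounded by powers of $\fl$, so \eqref{e:lind} follows. By the method of moments, it identifies the limit of $Z_\ga$ and gives the asymptotic independence.

\emph{Wick powers.} Let $W_\ga=\mathcal H_\kb(Z_\ga(t),\fc_\ga(t))$. Let $W_{\ga,\varsigma}$ be the same expression for the mollified field, with the variance of the mollified $Z^G_\ga$. For even $p$, consider
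\[\E|\Pi_j(W_\ga-W_{\ga,\varsigma})(t,x)|^p .\]
By \eqref{e:lind}, replacing $Z_\ga$ by $Z_\ga^G$ changes this by $o(1)$, uniformly in $j,t,x,\varsigma$. For $Z_\ga^G$, hypercontractivity reduces the estimate to $p=2$, and Wick's formula gives integrals of products of $|\kb|$ covariances. By \eqref{e:log} the result is $O((j+2)^C)$. By dominated convergence it tends to $0$ as $\ga\to0$ and then $\varsigma\to0$.

Summing over $j$ with the weights $2^{j(2-\nu p)}$, for large $p$, shows that $W_\ga-W_{\ga,\varsigma}\to0$ in $L^p([0,T];\cC^{-\nu})$ in the same order of limits. For fixed $\varsigma$, $W_{\ga,\varsigma}$ converges jointly with $Z_\ga$, by continuity. Hence so does $W_\ga$. Finally, $Z_\ga^{:\kb:}$ is a linear combination of such fields whose coefficients are polynomials in $\fc_\ga(t)-\fc_\ga$.
\end{proof}

\section{The nonlinear process}\label{s:nonlin}

From now on $\fc_\ga$ is the constant associated with $f=h$. The drift that we want to produce is
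\[
V(u)=\ga\ell^{-2}P_\ga(u/\ga),\qquad P_\ga=e^{-\frac12\fc_\ga:\nabla^2}P .
\]
It is equivariant. Its part of degree $N$ is $(1+O(\ga^{3/2}))P_N$, its part of degree $N-1$ vanishes, and its coefficients of degree $p\le N-2$ are $O(\ga^{N-p}\fl^N)$. We also fix
\[r=\ga^\epsilon,\qquad\epsilon=\kappa_0/(100N^2).\]
The corrector will be estimated as if the fields had size $r$, which is much larger than their true size. At this amplitude the noise is a small perturbation.

\subsection{Polynomials in local averages}

Let $\cP$ be the algebra of finite sums $F=\sum_{p\ge0}F_p$, where $F_0\in\R$ and $F_p$ lies in the completed $p$-th symmetric projective tensor power of $\cB$. Thus $\|F_p\|_{k,L}$ is the infimum of $\sum\|f_1\|_{k,L}\cdots\|f_p\|_{k,L}$ over all ways of writing $F_p$ as a sum of monomials $f_1\cdots f_p$. Multilinear estimates need only be checked on monomials. Translations, the convolutions $w*F$, and the symmetries extend to $\cP$. We call $F$ \emph{even} if it is invariant under inversion.

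The evaluations $F[\sigma]$ and $F[\pi]$ are extended multiplicatively. In particular, for a monomial, $F[\pi]$ is the product of the expectations of its factors. All degrees below are bounded independently of $\ga$.

The norms \emph{at radius $a$} are $\|F\|_{k,L,a}=\sum_pa^p\|F_p\|_{k,L}$. They are submultiplicative. If $\sigma$ has size $a$, H\"older's inequality gives
\begin{equation}\label{e:holder}
\|F[\sigma]\|_{L^p}\lesssim\|F\|_{k',\infty,a}.
\end{equation}
We write $F=\cO_L(\delta)$ if $\|F\|_{k,L,r}\lesssim\delta$ for all $k$. We call $F$ \emph{negligible} if
\[\|F\|_{k,\infty,a}\lesssim r^{1/4}a^N\quad\text{for all $k$, uniformly in }a\in[\ga,a_0].\]
The same terms apply to ordinary polynomials $\sum q_\beta u^\beta$, with the norm $\sum|q_\beta|a^{|\beta|}$. We record three facts.
\begin{itemize}
\item If $F=\cO_\infty(1)$, its terms of degree larger than $N$ are negligible, since $a_0\le r^{N+2}$.
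\item Terms of degree $N-1$ or $N$ with coefficients $O(\ga^{3/2})$ are negligible.
\item $V(h)$ has norms $O(a^N\fl^N)$ at every radius $a\ge\ga$.
\end{itemize}

We now lift the generator to $\cP$. For $\varphi\in\cA$, the observable $\tau_z\varphi$ is represented by $\iota_z\varphi=\mu(\varphi)+\ga^{-2}\mathbf 1_{\{z\}}(\varphi-\mu(\varphi))\in\R\oplus\cB$. Let $c_\beta(\cdot,\eta;\theta)$ be the Taylor coefficients of $c$ at $u=0$. For $q\ge2$ set
\begin{equation}\label{e:Gamma}
\Gamma(f_1,\dots,f_q)=\ga^{2q-2}\sum_{|\beta|\le2N}\int(\tau_zh)^\beta\,\iota_z\Big(\int c_\beta\prod_{l=1}^qd_\eta f_l(z)\,\lambda(d\eta)\Big)dz .
\end{equation}
For $q=1$, let $\Gamma(f)$ be $\cG f$ plus the same expression with $c$ replaced by $c-c(\cdot,\cdot;0,0)$. Define $\cL=\cL^\theta$ by $\cL1=0$ and
\begin{equation}\label{e:product}
\cL(f_1\cdots f_p)=\sum_{\emptyset\ne I\subset\{1,\dots,p\}}\Gamma\big((f_l)_{l\in I}\big)\prod_{l\notin I}f_l .
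\end{equation}
By \eqref{e:jump}, this is the Kac generator on $\Z^2$ with the rates replaced by their Taylor polynomials of degree $2N$ in $u$. For $F_l\in\cP$, let $\Gamma(F_1,\dots,F_q)$ be the part of $\cL(F_1\cdots F_q)$ in which $I$ contains at least one factor of each $F_l$. Then \eqref{e:product} also holds with polynomials in place of the $f_l$.

\begin{lemma}\label{lem:Gamma}
We have $\|\cL^\theta f-Af\|_{k,L,a}\lesssim(a^2+|\theta|)\|f\|_{k',L}$ for $a\le1$, and $\|\partial_\theta\cL^\theta f\|_{k,L,1}\lesssim\|f\|_{k',L}$. For $q\ge2$,
\begin{equation}\label{e:Gbound}
\|\Gamma(f_1,\dots,f_q)\|_{k,L,1}\lesssim\ga^{2q-2}\int\ang{z/L}^{k'}\prod_lf_l^*(z)\,dz,
\end{equation}
and the same bound holds for $\partial_\theta\Gamma$.
\end{lemma}

\begin{proof}
Restrict $z$ in \eqref{e:Gamma} to a unit square. Expand $K_\ga$ in a Fourier series on a fixed larger square. This gives $\tau_zh=\sum_ja_je_j(z)h_j$, where $\sum|a_j|\lesssim1$, $|e_j|\le1$, and the $h_j\in\cB^m$ are uniformly bounded and supported near the unit square. The $z$-integral now involves only the $e_j(z)$ and the last factor. It produces a constant plus one element of $\cB$, and both are bounded by the supremum of $\prod_lf_l^*$ on the square. Summing over squares gives \eqref{e:Gbound}.

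The same argument applies for $q=1$ and to the $\theta$-derivatives. At $\theta=0$, the part of $\Gamma(f)$ of degree at most one is $Af$, which gives the first claim.
\end{proof}

\subsection{Renormalization of the polynomial}

The \emph{local part} of $F\in\cP$ is its value on the homogeneous equilibria of the medium,
\[\loc_\theta F=\big[F[\mu_{u,\theta}]\big]_{\le N}.\]
By \eqref{e:alpha} and Lemma~\ref{lem:medium}(c), for $f=O_\infty(1)$,
\begin{equation}\label{e:loclin}
\loc_\theta f-\alpha(f)u\ \text{ has norm $O(a^2+|\theta|)$ at radius $a\le1$}.
\end{equation}
Hence $\loc_\theta$ is bounded at every radius $a\in[\ga,1]$, and it preserves negligibility.

Put $\bar f=\int f(x)\,dx$, so that $f[\mu_{u,\theta}]=\mu_{u,\theta}(\bar f)$. Since $\int\w\Psi=\int_0^\infty\rho_t\,dt=I$, we have $(A\Psi)[\mu_{u,\theta}]=0$. Also $h[\mu_{u,\theta}]=M_\theta(u)$. So, up to the Taylor remainder of the rates, $(\cL^\theta f)[\mu_{u,\theta}]$ equals $\mu_{u,\theta}(\cG_{M_\theta(u),\theta}\bar f)$. Subtracting $\mu_{u,\theta}(\cG_{u,\theta}\bar f)=0$, we obtain
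\begin{equation}\label{e:exact}
(\cL^\theta f)[\mu_{u,\theta}]=\mathsf a_f(u,\theta)\,(M_\theta(u)-u)+\sum_{|\beta|=2N+1}\mathsf b_{f,\beta}(u,\theta)M_\theta(u)^\beta .
\end{equation}
Here $\mathsf a_f=\int_0^1\mu_{u,\theta}(\partial_u\cG_{u+s(M_\theta(u)-u),\theta}\bar f)\,ds$. The functions $\mathsf a_f$ and $\mathsf b_{f,\beta}$ are smooth, with derivatives bounded by norms of $f$, and $\mathsf a_\Psi(0,0)=I$. In particular, for $f=O_\infty(1)$, coefficient by coefficient,
\begin{equation}\label{e:locL}
\loc_\theta\cL^\theta f=\mathsf a_f(0,0)P_N+O(|\theta|).
\end{equation}

For a corrector $\chi\in\cP^m$, define the \emph{defect}
\begin{equation}\label{e:D}
D^\theta=\cL^\theta(\Psi+\chi)-A\Psi-V(h).
\end{equation}
The parameters can be used to adjust its local part.

\begin{lemma}\label{lem:tune}
Let $\chi=\cO_\infty(r^{5/3})$ be equivariant. On $|\theta|\le\ga$, the coefficients of $\loc_\theta D^\theta$ have $\theta$-derivatives $O(r^{-N-3})$. Suppose that $|\theta|\le\ga^{3/2}$, and that $q$ is an equivariant polynomial of degree at most $N-2$ whose largest coefficient $|q|$ is at most $\ga^{3/2}$. Then there is $\theta'\in\theta+\Theta$ with
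\[[\loc_{\theta'}D^{\theta'}-\loc_\theta D^\theta]_{\le N-2}=q,\qquad|\theta'-\theta|\lesssim r^{-N}|q| .\]
\end{lemma}

\begin{proof}
By \eqref{e:product} and \eqref{e:exact},
\[D^\theta[\mu_{u,\theta}]=\mathsf a(u,\theta)(M_\theta(u)-u)-V(M_\theta(u))+\mathsf e(u,\theta).\]
The matrix $\mathsf a$ is $\mathsf a_\Psi$ plus the terms obtained from $\chi$ by replacing one factor $f$ by $\mathsf a_f$ and evaluating the others. The function $\mathsf e$ collects the terms with $|I|\ge2$ and the last sum in \eqref{e:exact}.

Consider a product of $p$ factors $f[\mu_{u,\theta}]$ with $f=O_\infty(1)$. Differentiate it at most $N$ times in $u$ and once in $\theta$, and set $u=0$. The result is $O(r^{p-N-1})$, since undifferentiated factors are $O(\ga)$. So the Taylor coefficients up to degree $N$ of $\mathsf a$ and $\partial_\theta\mathsf a$ are $O(r^{-N-2})$, and those of $\partial_\theta\mathsf e$ are $O(\ga^2r^{-N-3})$. This proves the first claim.

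Up to degree $N-2$, the coefficients of $M_\theta(u)-u$ and of $V'(M_\theta(u))$ are $O(\ga)$. Therefore
\[
\partial_\theta[\loc_\theta D^\theta]_{\le N-2}=[\mathsf a(\cdot,0)\,\partial_\theta M_0]_{\le N-2}+O(\ga r^{-N-3}).
\]
At radius $r$ we have $[\mathsf a(\cdot,0)]_{\le N}=I+O(r^{2/3})$, and multiplication by $\mathsf a(\cdot,0)$ preserves equivariance. By (M3), the main term is thus a bijection from $\Theta$ onto the equivariant polynomials of degree at most $N-2$, with inverse $O(r^{-N})$. Since $\ga r^{-2N-3}\to0$, the contraction principle gives $\theta'$.
\end{proof}

Suppose now that $\chi=\cO_L(r^{5/3})$ has no constant term and that $|\theta|\le\ga^{3/2}$. Define the \emph{corrected field}
\[Rf=f+\w f*\chi,\]
and extend $R$ multiplicatively to $\cP$. By \eqref{e:split}, $Rf=\w f*(\Psi+\chi)+\cG^{-1}Af$. Hence
\begin{align}
\cL Rf&=\w f*(A\Psi+V(h)+D)+\cL\cG^{-1}Af\label{e:LR1}\\
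&=RAf+\w f*(V(h)+D)+\mathsf EAf,\label{e:LR2}
\end{align}
where $\mathsf Ef=(\cL-A)\cG^{-1}f-\w f*\chi$. By Lemma~\ref{lem:Gamma}, for $L'\ge L$ and $\ga\le a\le r$,
\begin{equation}\label{e:E}
\|Rf-f\|_{k,L',a}+\|\mathsf Ef\|_{k,L',a}\lesssim ar^{2/3}\|f\|_{k',L'} .
\end{equation}
The point of \eqref{e:LR2} is that $\mathsf E$ acts on $Af$, which decays like $1/t$ along the linear flow.

We also need to bound the noise terms. For $q\ge2$, $f^1,\dots,f^q=O_L(1)$ and $t\le L'^2$,
\begin{equation}\label{e:ito}
\Gamma(Rf^1_t,\dots,Rf^q_t)=\cO_{L'}(\ga^{2q-2}\ang t^{-1}).
\end{equation}
To see this, write $Rf^l_t=f^l_t+\int\w f^l_t(x_l)\tau_{x_l}\chi\,dx_l$, expand $\chi$ into monomials, and apply \eqref{e:Gbound}. In a monomial of $\tau_{x_l}\chi$, one factor $\varphi$ belongs to $I$ and contributes $\varphi^*(z-x_l)$. Each other factor contributes its norm times $r$ or $\ga^2$. The sum over monomials therefore costs $O(r^{5/3}/r)$. The spatial weights are distributed using $\ang{x_l/L'}\le\ang{z/L'}\ang{(z-x_l)/L'}$ and the same inequality with $x_l$ and $z$ exchanged. For $l\ge2$ we integrate over $x_l$, using the uniform bound $\ang t^{-1}$ from Proposition~\ref{prop:sg}(a). Then we integrate over $z$ and $x_1$, using $f^1_t=O_{L'}(1)$.

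\begin{proposition}[Boltzmann--Gibbs principle of order $N$]\label{prop:BG}
There are $\theta_\ga\in\theta^\circ_\ga+\Theta$ with $|\theta_\ga|\le\ga^{2-\kappa_0}$, and $\chi=\cO_{\ell r^{1/6}}(r^{5/3})$ without constant term, such that the defect \eqref{e:D} is negligible.
\end{proposition}

\begin{proof}
Put $L_j=r^{-j/6}$ and $\delta_j=r^2L_j^{-2}$. We construct $\theta_j\in\theta^\circ_\ga+\Theta$ and $\chi_j$, with defect $D_j$, such that:
\begin{enumerate}
\item[(1)] $\chi_j=\cO_{L_j}(r^{5/3})$, and $\chi_j$ has no constant term;
\item[(2)] $D_j=Q_j+W_j$, with $Q_j=\cO_{L_j}(\delta_j)$ and $W_j$ negligible;
\item[(3)] $\loc_{\theta_j}D_j$ is negligible;
\item[(4)] $|\theta_j|\lesssim\ga^2r^{-N-1}\prod_{i<j}(1+r^{-2N-3}\delta_i)$.
\end{enumerate}
All our operations commute with the symmetries, so $\chi_j,Q_j,W_j$ will be even and equivariant. Constants may depend on $j$, because the number of steps will not depend on $\ga$. The factors in (4) are $O(r^{-2N-1})$, and they are $O(1)$ for $i\ge6N+3$. So (4) implies $|\theta_j|\lesssim\ga^2r^{-20N^2}=\ga^{2-\kappa_0/5}$.

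\emph{Start.} Let $\chi_0=0$. By Lemma~\ref{lem:Gamma}, (2) holds for any $|\theta|\le\ga$. By \eqref{e:locL}, $[\loc_\theta D^\theta]_{\le N-2}$ has coefficients $O(\ga^2\fl^N)$ at $\theta=\theta_\ga^\circ$. Lemma~\ref{lem:tune} gives a point $\theta_0$, satisfying (4), at which it vanishes. The two copies of $P_N$ cancel, so the coefficients of degrees $N-1$ and $N$ are $O(\ga^{3/2})$. This gives (3).

Now assume (1)--(4) for $j$. Drop this index, and put $L'=L_{j+1}$ and $T=L'^2$. Then $T\delta=r^{5/3}$ and $\delta_{j+1}=r^{1/3}\delta$.

\emph{Step 1: the defect decays under the linear flow.} By moving terms into $W$, we may assume that $Q$ has degree at most $N$. Let $q(u)$ be obtained from $Q$ by replacing each factor $f$ by $\alpha(f)u$. By \eqref{e:loclin}, $q-\loc Q$ is $O(r\delta)$ at radius $r$. By (2) and (3), $\loc Q$ is negligible. So $Q^\circ=Q-q(h)$ satisfies
\begin{equation}\label{e:step1}
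Q^\circ=\cO_L(\delta),\qquad D=Q^\circ+\cO_L(r\delta)+\text{negligible},
\end{equation}
and it has no constant term. Let $Q_t^\circ$ be obtained by replacing each factor $f$ by $f_t$. Expand each factor of $Q^\circ_T$ by Proposition~\ref{prop:sg}(b). The terms containing only $\alpha$ add up to zero, because $\alpha(h)=I$. The terms containing one $\beta_l$ and otherwise only $\alpha$ add up to zero, because $Q^\circ$ is even. Every other term gains a factor $L^2/T$. Hence
\begin{equation}\label{e:decay}
Q_T^\circ=\cO_{L'}(r^{1/3}\delta).
\end{equation}

\emph{Step 2: the new corrector.} With $R$ built from the current corrector $\chi$, set
\[\chi_{j+1}=\chi+\chi',\qquad\chi'=\int_0^TRQ^\circ_t\,dt=\cO_{L'}(T\delta).\]
Then (1) holds. For a monomial $f^1\cdots f^p$ of $Q^\circ$, formulas \eqref{e:product} and \eqref{e:LR2} give
\[
(\cL-\partial_t)\prod_lRf^l_t=\sum_i\Big(\mathsf EAf^i_t+\w f_t^i*Q+\w f^i_t*(V(h)+W)\Big)\prod_{l\ne i}Rf^l_t
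+\sum_{|I|\ge2}\Gamma\big((Rf_t^l)_{l\in I}\big)\prod_{l\notin I}Rf^l_t .
\]
We integrate over $[0,T]$ and sum over monomials. Removing one factor from $Q^\circ$ leaves a total weight $O(\delta/r)$ at every radius $a\le r$. The four types of terms are bounded as follows.
\begin{itemize}
\item The terms with $\mathsf E$ give $\cO_{L'}(r^{2/3}\fl\,\delta)$, by \eqref{e:E} and $Af_t=O_{L'}(\ang t^{-1})$.
\item The terms with $Q$ give $\cO_{L'}(T\delta^2/r)=\cO_{L'}(r^{2/3}\delta)$.
\item The terms with $V(h)+W$ have norms $O(T\delta r^{-1}a^N\fl^N)=O(r^{2/3}\fl^Na^N)$ at radius $a$. They are negligible.
\item The terms with $|I|\ge2$ give $\cO_{L'}(\ga^2r^{-2}\fl\,\delta)$, by \eqref{e:ito}.
\end{itemize}
The time derivative integrates to $RQ_T^\circ-RQ^\circ$, and $RQ^\circ=Q^\circ+\cO_L(r^{2/3}\delta)$ by \eqref{e:E}. Together with \eqref{e:step1} and \eqref{e:decay}, this shows that the new defect at the old parameter is
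\begin{equation}\label{e:step2}
D+\cL\chi'=\cO_{L'}(r^{1/3}\delta)+\text{negligible}.
\end{equation}

\emph{Step 3: retuning.} We compute $\loc\cL\chi'$ from \eqref{e:product} and \eqref{e:LR1}. We know that $\loc A\Psi=0$. By (3), $\loc(V(h)+D)$ is $O(a^N\fl^N)$ at radius $a\in[\ga,a_0]$. So the first term of \eqref{e:LR1} makes a negligible contribution, as in Step~2.

By \eqref{e:locL}, the local part of the second term $\cL\cG^{-1}Af_t$ is $O(\ang t^{-1})P_N+O(|\theta|\ang t^{-1})$. The multiple of $P_N$ contributes $O(a^N\fl\,\delta/r)$ at radius $a$, which is negligible. The rest, together with the terms with $|I|\ge2$, is $O((|\theta|+\ga^2)r^{-2}\fl\,\delta)$ at radius $r$. Its parts of degrees $N-1$ and $N$ are negligible. Thus
\[
\loc(D+\cL\chi')=\tilde q+\text{negligible},\qquad|\tilde q|\lesssim(|\theta|+\ga^2)r^{-N-3}\delta,
\]
with $\tilde q$ equivariant and of degree at most $N-2$.

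Apply Lemma~\ref{lem:tune} to $\chi_{j+1}$ and $-\tilde q$, and call the result $\theta_{j+1}$. Then (4) holds, and $|\theta_{j+1}-\theta|\le\ga^{7/4}\delta$. The coefficients of degrees $N-1$ and $N$ of the local part change by $O(\ga^{3/2})$, so (3) holds. By Lemma~\ref{lem:Gamma} the defect changes by $\cO_{L'}(\ga^{7/4}\delta)$, so \eqref{e:step2} gives (2). This completes the induction.

\emph{End.} Let $J$ be the largest integer with $L_J^2\le\ga^{1-N}r^{1/3}$. It depends only on $N$ and $\epsilon$, and $L_J\lesssim\ell r^{1/6}$. At radius $a\in[\ga,a_0]$, the non-constant part of $Q_J$ has norms $O(a\delta_J/r)=O(a\ga^{N-1}r^{1/3})$, so it is negligible. The constant term of $Q_J$ equals its own local part, so by (3) it is negligible too. Take $\chi=\chi_J$ and $\theta_\ga=\theta_J$.
\end{proof}

\subsection{Approximation of the nonlinear dynamics}

We now run the dynamics with parameter $\theta_\ga$, stopped at level $a$. Let $U$ solve, on the continuum torus of side $\ell$,
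\begin{equation}\label{e:U}
\Lambda\partial_tU=\Delta U+V(h[t,\cdot]),\qquad U(0)=\Lambda^{-1}\Psi[0,\cdot].
\end{equation}

\begin{proposition}\label{prop:mild}
Let $\ga\le a'\le a\le a_0$, let $\sigma_0$ have size $a'$, and let $f\in\{h,\Lambda^{-1}\Psi\}$. For all $T,\kappa>0$, w.o.p.\ the following holds for all $x$ and all $t\le\ft\wedge T\ell^2$:
\[
|f[t,x]-U(t,x)-\mathsf Z^f(t,x)|\le\ga^{-\kappa}\big(ar^{1/4}(1+ta^{N-1})+a'\ang t^{-1/2}\big).
\]
\end{proposition}

\begin{proof}
We first compare $\mathscr L$ with $\cL$ on $Rf_t=f_t+w_t*\chi$. The corrector is localized on the scale $\ell r^{1/6}$. Up to $O(\ga^\infty)$ we may therefore restrict its factors to $|x|\le\ell/8$ and truncate their range as in Section~\ref{s:stop}. It then feels at most one periodic copy of each jump. By linearity and translation invariance, $\mathscr LRf_t$ and $(\cL Rf_t)[\sigma]$ differ, up to $O(\ga^\infty)$, only through the Taylor remainder of the rates.

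The configuration has size $a\le r$. So, by \eqref{e:jump} and H\"older's inequality, a jump at $z$ changes $(w_t*\chi)[\sigma]$ by at most
\begin{equation}\label{e:chijump}
C\ga^2r^{2/3}\sum_{z'\equiv z}(|w_t|*b)(z')\quad\text{in }L^p,
\end{equation}
for some $b\ge0$ with $\int b\le1$. These bounds have sum $O(1)$ over $z$. Hence, before time $\ft$, the difference between the two generators is $O(a^{2N+1})$ in $L^p$.

Define
\[
\mathcal E(t,x)=f[t,x]-f_t[0,x]-\int_0^t(w_{t-s}*V(h))[s,x]\,ds-\mathsf Z^f(t,x).
\]
Apply Dynkin's formula to $s\mapsto\tau_xRf_{t-s}$ and use \eqref{e:LR2}. On $\{t\le\ft\}$, up to $O(ta^{2N+1})$ in $L^p$, we obtain
\begin{align*}
\mathcal E(t,x)={}&\int_0^t\big(w_{t-s}*D+\mathsf EAf_{t-s}\big)[s,x]\,ds\\
&+(w_t*\chi)[0,x]-(w_0*\chi)[t,x]+\mathsf M_t\big(s\mapsto\tau_x(w_{t-s}*\chi)\big).
\end{align*}
By \eqref{e:holder}, Proposition~\ref{prop:BG} and \eqref{e:E}, the integral is $O(tr^{1/4}a^N+ar^{2/3}\fl)$ in $L^p$. The two boundary terms are $O(ar^{2/3})$. For $t\le T\ell^2$ the periodization of $|w_t|$ is $O(\ang t^{-1})$. So \eqref{e:BR} and \eqref{e:chijump} bound the martingale by $O(\ga r^{2/3}\fl^{1/2})$. Thus
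\[\|\mathcal E(t,x)\mathbf 1_{\{t\le\ft\}}\|_{L^p}\lesssim ar^{1/4}(1+ta^{N-1}).\]
By the definition of $\mathsf Z^f$, $\mathcal E(t,x)$ is the integral over $s\in[0,t]$ of $((\mathscr L-A)f_{t-s}-w_{t-s}*V(h))[s,x]$. It is therefore Lipschitz in $t$ with constant $O(\fl)$. A union bound over the lattice and a time grid of mesh $\ga^2$ makes the estimate uniform w.o.p., at the cost of an arbitrarily small power of $\ga$.

In the same way, \eqref{e:split} shows that $f_t[0,x]=(w_t*\Psi)[0,x]+O(\ga^{-\kappa/2}a'\ang t^{-1}+\ga^2)$, and that $|\Psi[0,x]|\le\ga^{-\kappa/2}a'$, uniformly w.o.p.

It remains to replace $w_t$ by the continuum kernel $H_t$. By Proposition~\ref{prop:sg}(c), the two convolution operators differ by $O(\ang t^{-1/2}+\ga^{1/2})$ in the uniform norm. This is admissible for the initial term. In the nonlinear term it costs $O(a^N\fl^N(t^{1/2}+\ga^{1/2}t))$. This is also admissible, because $a^{N-1}t^{1/2}\le a^{1/2}(1+ta^{N-1})$ and $a^{1/2}\le r$.
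\end{proof}

\subsection{The Da Prato--Debussche decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa=\epsilon/(10N)$, $a=\ga^{1-\kappa}$ and $a'=\ga^{1-\kappa/4}$. Put $Y_\ga(t,x)=\ga^{-1}U(\ell^2t,\ell x)$ and $\ft'=\ell^{-2}\ft$. By Proposition~\ref{prop:mild}, w.o.p.\ we have, for $t\le\ft'\wedge T$,
\begin{equation}\label{e:rem}
X_\ga=Y_\ga+Z_\ga+\mathcal R_\ga,\qquad\|\mathcal R_\ga(t)\|_\infty\le\ga^{-(N+1)\kappa}r^{1/4}+\ga^{-\kappa/2}\ang{\ell^2t}^{-1/2}.
\end{equation}
Equation \eqref{e:U} becomes $\Lambda\partial_tY_\ga=\Delta Y_\ga+P_\ga(X_\ga)$. Moreover
\[P_\ga(Y_\ga+Z_\ga)=\sum_\kb\frac{\partial^\kb P(Y_\ga)}{\kb!}Z_\ga^{:\kb:}.\]
So, up to time $\ft'$, $Y_\ga$ solves the continuum equation \eqref{e:Y} with the data $X_\ga^0$, $Z_\ga^{:\kb:}$ and
\[\mathcal F_\ga=\big(P_\ga(X_\ga)-P_\ga(X_\ga-\mathcal R_\ga)\big)\mathbf 1_{\{t<\ft'\}}.\]
Before $\ft'$ we have $|X_\ga|\le\ga^{-\kappa}$, and hence $|\mathcal F_\ga|\lesssim\ga^{-(N-1)\kappa}|\mathcal R_\ga|$. By \eqref{e:rem}, $\mathcal F_\ga\to0$ in $L^4([0,T];L^\infty)$ in probability.

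By (I2), Proposition~\ref{prop:Z} and Skorokhod's theorem, we can couple the processes so that $Z_\ga$ and all the data converge almost surely. Let $v_\ga$ and $v$ be the corresponding remainders from Section~\ref{s:spde}. On $\{T<T_*\}$ we have $v_\ga\to v$ in $C([0,T];\cC^{1/2})$. By uniqueness, $Y_\ga=e^{t\Lambda^{-1}\Delta}X_\ga^0+v_\ga$ up to time $\ft'\wedge T$.

By (I1) and Proposition~\ref{prop:Z}, $X^0_\ga$ and $Z_\ga$ are bounded by $\ga^{-\kappa/2}$ w.o.p. So on $\{T<T_*\}$, outside an event of vanishing probability, \eqref{e:rem} gives $\|X_\ga(\ft'\wedge T)\|_\infty\le C\ga^{-\kappa/2}<\ga^{-\kappa}$. This forces $\ft'>T$, so the stopped and the original dynamics agree on $[0,T]$. The conclusion now follows from \eqref{e:rem}.
\end{proof}

\section{The stationary states}\label{s:stat}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
The hypotheses force $N$ to be odd and $P_N$ to have a negative coefficient. They also give $M_0(b)\le b-cb^N$ for $0\le b\le\max g$. Call $a$ \emph{admissible} if $\sup_x|h[0,x]|\le a$ w.o.p.\ under $\pi_\ga$.

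\emph{Step 1: $a_0$ is admissible.} Consider the dynamics on the torus with all $u_i$ frozen at $b\in[0,\max g]$, started from any configuration. Apply Lemma~\ref{lem:apriori} at the point $(b,\theta_\ga)$, together with a time grid as in Proposition~\ref{prop:Z}. It shows that w.o.p., uniformly in $b$ and in the initial state, the Kac field stays below $M_{\theta_\ga}(b)+\ga^{2/3}$ at all times in $[\ga^{-1},\ga^{-2}]$. By attractiveness, this process dominates the Kac dynamics as long as the field of the latter is at most $b$.

Set $b_0=\max g$ and $b_{i+1}=M_{\theta_\ga}(b_i)+\ga^{2/3}$. Inductively, the field of the Kac dynamics is at most $b_i$ during $[i\ga^{-1},\ga^{-2}]$, and the failure probabilities add up. While $b_i\ge a_0$ we have $b_{i+1}\le b_i-\frac c2\ga^{1/2}$. So the bound falls below $a_0$ after $O(\ga^{-1/2})$ steps. The lower bound is proved in the same way.

\emph{Step 2: $\ga^{1-\kappa}$ is admissible for every $\kappa>0$.} Let $a\in[\ga,a_0]$ be admissible. The total jump rate is $O(n^2)$, so w.o.p.\ the stationary process does not cross the level $a$ during any polynomial time. Lemma~\ref{lem:apriori} at time $\ga^{-1}$ then shows that $\pi_\ga$ has size $a$.

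Let $t=\min(\ell^2,a^{1-N}r^{-1/8})$. By Propositions~\ref{prop:Z} and~\ref{prop:mild}, w.o.p.
\[|h-U|\le e:=\ga^{-\kappa}(ar^{1/8}+\ga)\quad\text{on }[t/2,t].\]
Wherever $U\ge2e$ we have $h\ge U/2\ge\ga^{1-\kappa}$, and therefore $V(h)\le-cU^N$. The symmetric statement holds where $U\le-2e$. Comparing \eqref{e:U} with spatially constant super- and subsolutions gives $\|U(t)\|_\infty\le2e+Ct^{-1/(N-1)}$. By stationarity, $\ga^{-2\kappa}(ar^{1/(8N)}+\ga)$ is admissible. For small $\kappa$, finitely many repetitions reach the level $\ga^{1-3\kappa}$. In particular $\pi_\ga$ satisfies (I1).

\emph{Step 3: $X^0_\ga$ is tight.} We use the notation from the proof of Theorem~\ref{thm:main}. Now $\ft'>1$ w.o.p., and $\mathcal F_\ga\to0$ uniformly on $[\frac12,1]$. On this interval $Y=Y_\ga$ solves
\[\Lambda\partial_tY=\Delta Y+P_N(Y)+\sum_{j<N}Y^jz_j ,\]
where the $z_j$ are bounded in probability in $L^p([\frac12,1];\cC^{-\nu})$ for all $p$ and $\nu>0$.

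We apply the energy estimate of \cite{MWg,TW}. Test the equation with $Y^{q-1}$, for even $q$, and put $\mathcal K=1+\int Y^{q-2}|\nabla Y|^2+\int Y^{q+N-1}$. For $b=q-1+j$, Besov duality and interpolation give
\[
\Big|\int Y^bz_j\Big|\lesssim\|z_j\|_{\cC^{-\nu}}\big(\|Y^b\|_{L^1}+\|Y^b\|_{L^1}^{1-\nu}\|\nabla(Y^b)\|_{L^1}^\nu\big).
\]
Here $\|Y^b\|_{L^1}\le\mathcal K^{1-1/(q+N-1)}$. Also $\|\nabla(Y^b)\|_{L^1}\lesssim\mathcal K^C$, by the Cauchy--Schwarz inequality and the Sobolev embedding for $Y^{q/2}$. For small $\nu$ the total power of $\mathcal K$ is less than one. Young's inequality then yields
\[
\frac d{dt}\|Y\|_{L^q}^q+c\|Y\|_{L^q}^{q+N-1}\le\mathsf F(t):=C\Big(1+\sum_j\|z_j(t)\|_{\cC^{-\nu}}\Big)^C .
\]
Hence $\|Y(1)\|_{L^q}^q\le C+\int_{1/2}^1\mathsf F$, whatever the value of $Y(\frac12)$.

So $Y_\ga(1)$ is bounded in probability in every $L^q$, and therefore tight in every $\cC^{-\nu}$. Propositions~\ref{prop:Z} and~\ref{prop:mild} with $f=\Lambda^{-1}\Psi$ show that $\ga^{-1}\Lambda^{-1}\Psi[\ell^2,\ell\,\cdot]$ is tight as well. By stationarity it has the law of $X_\ga^0$.

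\emph{Step 4: identification.} Every sequence $\ga\to0$ has a subsequence along which (I2) holds. Along it, Theorem~\ref{thm:main} gives $X_\ga(t)\to X(t)$ in law for every $t>0$. The law of $X_\ga(t)$ does not depend on $t$. Its limit is therefore invariant for \eqref{e:spde}, and by \cite{RZZ} it is the measure \eqref{e:measure}.
\end{proof}

\appendix
\section{Estimates on the kernel}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
Let $\omega\in[-\pi/\ga,\pi/\ga]^2$. By Poisson summation, $\hat K_\ga$ and its derivatives are $O(\ang\omega^{-k})$, and they differ from those of $\hat K$ by $O(\ga)$. By Lemma~\ref{lem:medium}, $\hat\rho$ is holomorphic for $\operatorname{Re}\zeta>-c$. After decreasing $c$, it is $O(\ang\zeta^{-1})$ there, together with all its $\omega$-derivatives. Both functions are even in $\omega$. Put $\mathsf m=I-\hat K_\ga\hat\rho$ and $d=|\zeta|+|\omega|^2$. Then
\begin{equation}\label{e:m}
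\mathsf m=\zeta\Lambda+|\omega|^2I+O(d^2+\ga d).
\end{equation}

We claim that, for some $c_1>0$,
\[
|\mathsf m^{-1}|\lesssim1+d^{-1}\quad\text{whenever }\operatorname{Re}\zeta\ge-c_1\min(1,|\operatorname{Im}\zeta|+|\omega|^2).
\]
For small $d$ this follows from \eqref{e:m}, homogeneity, and the condition on $\Lambda$ in (M4). For large $d$, the product $\hat K_\ga\hat\rho$ is small. For intermediate $d$ it follows from (M4) and compactness. Since $|\partial_\omega\mathsf m|\lesssim\min(1,|\omega|)$ and the higher derivatives are bounded, we also get $|\partial_\omega^b\mathsf m^{-1}|\lesssim(1+d^{-1})^{1+|b|/2}$.

Write \eqref{e:Ghat} as $\hat K_\ga\hat\rho+(\hat K_\ga\hat\rho)^2+(\hat K_\ga\hat\rho)^3\mathsf m^{-1}$. The first two terms are transforms of kernels that decay exponentially in $t$ and rapidly in $x$, together with their derivatives. Let $\mathsf g_t(\omega)$ be the inverse Laplace transform of the third term. Differentiate under the integral, and then move the contour to
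\[\zeta=\ang t^{-1}+\mathrm iy-c_1\min(1,|y|+|\omega|^2),\qquad y\in\R .\]
On this contour $d\gtrsim\ang t^{-1}+|y|+|\omega|^2$. Since $\int\ang y^{-2}e^{-ct\min(1,|y|)}dy\lesssim\ang t^{-1}$, we obtain, for $a\in\{0,1\}$,
\[
|\partial_t^a\partial_\omega^b\mathsf g_t(\omega)|\lesssim\ang t^{-a+|b|/2}\ang\omega^{-k}e^{-ct\min(1,|\omega|^2)} .
\]
Fourier inversion and integration by parts give the first claim.

For bounded $d$, \eqref{e:m} shows that the third term differs from $(\zeta\Lambda+|\omega|^2I)^{-1}$ by $O(1+\ga/d)$. This resolvent is the transform of $H$. We invert it along the same contour with the minimum replaced by $|y|+|\omega|^2$. The parts of both contours with $|y|+|\omega|^2\ge1$ contribute $O(e^{-ct})$ to the kernels. The remaining part contributes $O((t^{-1}+\ga)e^{-ct|\omega|^2})$ to $\mathsf g_t-\hat H_t$. Hence $|G_t-H_t|\lesssim t^{-1}(t^{-1}+\ga)$ for $t\ge1$. Taking the geometric mean with the bound $|G_t|+|H_t|\lesssim p_t^{2k}$ gives the second claim.
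\end{proof}

\end{document}
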